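\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bP}{\mathbf{P}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title[Mod $p$ homology in non-normal towers]{On the growth of mod $p$ homology in non-normal $p$-adic analytic towers}
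\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a complex of finite type whose fundamental group maps to a compact $p$-adic analytic group $G$. By a theorem of Harris, the normalized mod $p$ Betti numbers of the covers of $X$ attached to the principal congruence subgroups of $G$ converge. We prove that they converge to the same limit along every Farber chain of open subgroups of $G$, normal or not, and with arbitrary mod $p$ coefficient systems. This settles the approximation problem in characteristic $p$ for the Farber chains of a given $p$-adic analytic group. If $G$ is simple and adjoint, then any sequence of open subgroups whose index tends to infinity may be used.

Two applications are given. The mod $p$ homology of a compact Shimura variety of Hodge type is asymptotically concentrated in the middle degree along every Farber chain of levels at $p$. For a subgroup of an adjoint semisimple complex group, the normalized dimensions of homology with coefficients in large irreducible algebraic representations converge to the $\ell^2$-Betti numbers; this is the qualitative part of a conjecture of Guerrero S\'anchez and Souza.
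\end{abstract}
\maketitle

\section{Introduction}
\subsection{Normal towers}
Let $X$ be a connected CW complex of finite type, that is, with finitely many cells in each dimension, and let $\Gamma = \pi_1(X)$. Let $\Gamma_1 \supseteq \Gamma_2 \supseteq \cdots$ be subgroups of finite index, with corresponding covers $X_n$. If the $\Gamma_n$ are normal and have trivial intersection, then L\"uck~\cite{Luck94} proved that $b_i(X_n; \Q)/[\Gamma : \Gamma_n]$ converges to the $\ell^2$-Betti number $b_i^{(2)}(\widetilde{X})$ of the universal cover. Farber~\cite{Farber} showed that a weaker hypothesis suffices: for each $\gamma \neq 1$, the proportion of points of $\Gamma / \Gamma_n$ fixed by $\gamma$ should tend to zero. The extension matters in arithmetic, where towers such as $\Gamma_0(p^n)$ are far from normal.

The spectral methods behind these theorems are unavailable with coefficients in $\F_p$. It is conjectured that the limit still exists and is independent of the chain; see the surveys~\cite{Jaikin, Luck16}. This is known for amenable groups (cf.~\cite{LLS}), and there are vanishing theorems in low degrees for lattices of higher rank~\cite{Fraczyk, ABFG}. Another source of results is Iwasawa theory. Let $G$ be a compact $p$-adic analytic group with Lie algebra $\fg$, and let $\varphi: \Gamma \to G$ be a homomorphism. For an open subgroup $K \leq G$, write $X_K$ for the cover of $X$ with fiber $G/K$. If $G_l$ runs through the principal congruence subgroups of $G$, then a theorem of Harris~\cite{Harris} implies that
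\begin{equation} \label{equ:beta}
\beta_i = \lim_{l \to \infty} \frac{b_i(X_{G_l}; \F_p)}{[G : G_l]}
\end{equation}
exists and equals the rank of the completed homology of the tower; see Calegari and Emerton~\cite{CE} and Bergeron, Linnell, L\"uck, and Sauer~\cite{BLLS}.

This method treats subgroups that shrink to the identity, whereas the closures of the groups $\Gamma_0(p^n)$ shrink to a Borel subgroup. When $G$ is a product of copies of $\mathrm{SL}_2(\Z_p)$, Marshall~\cite{Marshall} and Hu~\cite{Hu} obtained strong bounds for particular non-normal subgroups, by arguments specific to that group. We know of no earlier result covering non-normal chains in a general $G$.

Our starting point is a construction of Schein and Waxman~\cite[Theorem~1.1 and Lemma~3.1]{SW}. Let $\mcO$ be the ring of integers of a $p$-adic field and $\fm$ its maximal ideal. They filter a mod $p$ principal series representation of $\GL_2(\mcO/\fm^n)$ by principal series of level $n-1$. To do so, they write functions on a fiber of $\mathbb{P}^1(\mcO/\fm^n) \to \mathbb{P}^1(\mcO/\fm^{n-1})$ as polynomials in the last digit, on which the stabilizer of the fiber acts triangularly, and then induce. Filtrations of this kind show that normalized Betti numbers decrease along a tower. We apply the same triangularity to several digits at once, in order to show that they decrease by a definite amount until they approach $\beta_i$.

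\subsection{Main results}
Let $k$ be a field of characteristic $p$. We keep the notation $X$, $G$, and $\varphi$ introduced above. The first two theorems hold for any ``subadditive function'' of representations in place of homology, and are proved in that generality.

\subsubsection{Farber chains}
A \emph{Farber chain} in $G$ is a decreasing sequence $(K_n)$ of open subgroups such that, for every $g \in G \setminus \{ 1 \}$, the proportion of points of $G/K_n$ fixed by $g$ tends to zero. A smooth representation of $K_n$ defines a local system on $X_{K_n}$. The next two statements are Corollary~\ref{cor:homology}.

\begin{thm} \label{thm:intro.farber}
Let $(K_n)$ be a Farber chain in $G$, and let $W_n$ be any non-zero finite-dimensional smooth $k$-representation of $K_n$. Then for every $i \geq 0$,
$$ \lim_{n \to \infty} \frac{\dim_k H_i(X_{K_n}, W_n)}{[G : K_n] \dim_k W_n} = \beta_i. $$
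In particular, $b_i(X_{K_n}; \F_p)/[G : K_n]$ has a limit, which is independent of the chain.
\end{thm}

\subsubsection{Arbitrary subgroups in the simple case}
For simple groups the subgroups need not even be nested.

\begin{thm} \label{thm:intro.simple}
Suppose that $\fg$ is a simple Lie algebra over $\Q_p$ and that $G$ acts faithfully on $\fg$. Then the conclusion of Theorem~\ref{thm:intro.farber} holds for every sequence of open subgroups with $[G : K_n] \to \infty$.
\end{thm}

For example, let $\Gamma$ be an arithmetic lattice in an adjoint absolutely simple group over a number field, and let $\mathfrak{p}$ be a prime above $p$. Then the theorem applies to all subgroups of $\mathfrak{p}$-power level in $\Gamma$.

\subsubsection{Shimura varieties}
The numbers $\beta_i$ can sometimes be computed from Scholze's vanishing theorem for completed cohomology~\cite{Scholze}. This gives the following, which is Corollary~\ref{cor:shimura}; compare the vanishing theorems at unipotent level of~\cite{CGJ}.

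\begin{thm} \label{thm:intro.shimura}
Let $X$ be a connected component of a compact Shimura variety of Hodge type and of sufficiently small tame level, and let $D = \dim_{\C} X$. Let $G$ be the $p$-adic closure of the arithmetic group $\pi_1(X)$. Along every Farber chain in $G$, the ratio $b_i(X_{K_n}; \F_p)/[G : K_n]$ tends to $0$ if $i \neq D$ and to $|\chi(X)|$ if $i = D$.
\end{thm}

\subsubsection{The weight aspect}
Marshall~\cite{Marshall} observed that mod $p$ bounds in non-normal towers control homology in characteristic zero as the weight varies. Guerrero S\'anchez and Souza~\cite{GS} conjectured that, for a subgroup of a semisimple complex group, the normalized dimensions of cohomology with coefficients in irreducible algebraic representations approximate the $\ell^2$-Betti numbers, with a controlled error. They proved this for products of copies of $\mathrm{SL}_2$, following work of Fu~\cite{Fu}. We obtain the convergence for all adjoint groups in Theorem~\ref{thm:weights}.

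\begin{thm} \label{thm:intro.weights}
Let $\bG$ be a connected adjoint semisimple group over $\C$, and suppose that $\pi_1(X)$ is a subgroup of $\bG(\C)$. Let $V_{\lambda_n}$ be irreducible representations of $\bG$ whose highest weights tend to infinity on each simple factor. Then
$$ \lim_{n \to \infty} \frac{\dim_{\C} H_i(X, V_{\lambda_n})}{\dim_{\C} V_{\lambda_n}} = b_i^{(2)}(\widetilde{X}). $$
\end{thm}

These results have two limitations. We give no rate of convergence, so we neither recover the power savings of~\cite{Marshall, Hu, Fu} in their special cases nor prove the error term conjectured in~\cite{GS}. Also, the Farber condition is imposed on all elements of $G$, and we do not compare the limits $\beta_i$ arising from different groups $G$. The approximation conjecture for arbitrary chains in $\Gamma$ is thus not resolved here.

\subsection{Overview of the paper}
In \S\ref{sec:prelim} we fix notation, introduce subadditive functions, and recall the theorem of Harris. In \S\ref{sec:digits} we use monomials in the $p$-adic digits to show that the permutation modules of an affine group detect its linear part. The main argument is in \S\ref{sec:main}. There we show that a closed subgroup of $G$ can be replaced by the kernel of its isotropy representation without changing the limit, and we deduce Theorems~\ref{thm:intro.farber}--\ref{thm:intro.shimura}. Theorem~\ref{thm:intro.weights} is proved in \S\ref{sec:weights}.

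\section{Preliminaries} \label{sec:prelim}
\subsection{Notation}
\subsubsection{Representations}
For a profinite group $K$, let $\Rep(K)$ be the category of finite-dimensional smooth representations of $K$ over $k$. A normal pro-$p$ subgroup of $K$ acts trivially on every irreducible object. If $K' \leq K$ is open and $W \in \Rep(K)$, then $\Ind_{K'}^K W \simeq W \otimes k[K/K']$. For a profinite set $Y$, we write $C(Y)$ for the space of locally constant functions $Y \to k$.

\subsubsection{Analytic groups}
Throughout, $G$ is a compact $p$-adic analytic group. Fix an $\Ad(G)$-stable $\Z_p$-lattice $L \subset \fg$. We use the following standard facts; see~\cite{DDMS} and~\cite[Part~II, Chapter~V]{Serre}.
\begin{enumerate}[label=(A\arabic*)]
\item \label{A1} There is $l_0$ such that, for $l \geq l_0$, the exponential maps $p^l L$ homeomorphically onto an open normal uniform pro-$p$ subgroup $G_l$, whose Frattini subgroup is $G_{l+1}$. The exponential intertwines $\Ad$ with conjugation, and $\Ad(\exp x) = \exp(\mathrm{ad}\, x)$ for $x \in p^l L$.
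\item \label{A2} Given $c \geq 1$, the map $x \mapsto \exp(p^l x)$ induces an isomorphism of groups $L/p^c L \simeq G_l/G_{l+c}$ for all large $l$.
\item \label{A3} A closed subgroup $H \leq G$ is analytic. If $\fh$ is its Lie algebra, then $H \cap G_l = \exp(p^l L \cap \fh)$ for all large $l$.
\end{enumerate}

\begin{dfn}
A closed subgroup $H \leq G$ is \emph{strongly core-free} if it contains no non-trivial subgroup whose normalizer in $G$ is open.
\end{dfn}

\begin{lem} \label{lem:core.free}
The closed subgroup $H$ is strongly core-free in each of the following cases.
\begin{enumerate}[label=(\alph*)]
\item $H$ is the intersection of a Farber chain.
\item $\fg$ is simple, $G$ acts faithfully on $\fg$, and $H$ is not open.
\item $G$ is open in $\bG(F)$, where $\bG$ is a connected split adjoint semisimple group over a finite extension $F/\Q_p$, and $H = G \cap \bP(F)$ for a parabolic subgroup $\bP$ containing no simple factor of $\bG$.
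\end{enumerate}
\end{lem}
\begin{proof}
Let $N \leq H$ be normalized by an open subgroup $G'$. We may assume that $N$ is closed. In case (a), every $g \in N$ fixes the points $xK_n$ with $x \in G'$. These form a proportion at least $[G : G']^{-1}$ of $G/K_n$, so $g = 1$.

In case (b), the Lie algebra of $N$ is a proper ideal of $\fg$, so $N$ is finite. Its centralizer is then open. Hence $N$ acts trivially on $\fg$, and $N = 1$.

In case (c), the group $G'$ is Zariski dense in $\bG$. Thus $N$ lies in the intersection of all conjugates of $\bP$. This is a normal subgroup of $\bG$ containing no simple factor, so it is trivial.
\end{proof}

\subsection{Subadditive functions}
\begin{dfn}
A function $d$ from the isomorphism classes of $\Rep(G)$ to $\mathbb{R}_{\geq 0}$ is \emph{subadditive} if $d(W_1 \oplus W_2) = d(W_1) + d(W_2)$ for all $W_1, W_2$, and $d(W) \leq d(W') + d(W/W')$ for all subrepresentations $W' \subseteq W$.
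\end{dfn}

The dimension of any half-exact $k$-linear functor with finite-dimensional values is subadditive. Examples are $\dim H_i(X, W)$, $\dim \Hom_G(W, \pi)$ for admissible $\pi$, and $\dim (M \otimes_{k[[G]]} W)$ for finitely generated $M$. The notion is a variant of that of a Sylvester rank function~\cite{Jaikin}.

Fix a subadditive function $d$. For an open subgroup $K \leq G$ and $W \in \Rep(K)$, put
$$ d_K(W) = \frac{d(\Ind_K^G W)}{[G : K]}, \qquad \delta(K) = \max_\sigma \frac{d_K(\sigma)}{\dim \sigma}, $$
where $\sigma$ runs over the finitely many irreducible objects of $\Rep(K)$. The function $d_K$ is subadditive on $\Rep(K)$. Define the \emph{defect} of $W$ by
$$ \Delta_K(W) = \delta(K) \dim W - d_K(W). $$
If $K' \leq K$ is open and $W \in \Rep(K')$, then transitivity of induction gives $d_K(\Ind_{K'}^K W) = [K : K'] \, d_{K'}(W)$. Hence
\begin{equation} \label{equ:defect.induced}
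\Delta_K(\Ind_{K'}^K W) = [K : K'] \left( \delta(K) \dim W - d_{K'}(W) \right).
\end{equation}

\begin{lem} \label{lem:defect}
Let $K \leq G$ be open, and let $U, W \in \Rep(K)$.
\begin{enumerate}[label=(\alph*)]
\item We have $\Delta_K(W) \geq 0$, and $\delta(K') \leq \delta(K)$ for every open $K' \leq K$.
\item If $W$ is a subquotient of $U^{\oplus r}$, then $\Delta_K(W) \leq r \Delta_K(U)$.
\end{enumerate}
\end{lem}
\begin{proof}
The first inequality follows by applying subadditivity to a composition series. The second then follows from~\eqref{equ:defect.induced}. For (b), note that $\Delta_K(W) \geq \Delta_K(W') + \Delta_K(W/W')$ whenever $W' \subseteq W$. Since defects are non-negative, they cannot increase on passing to a subquotient. They are also additive on direct sums.
\end{proof}

For a closed subgroup $H$, let $\delta(H)$ be the infimum of $\delta(K)$ over the open subgroups $K \supseteq H$. Thus $\delta(H) = \lim_l \delta(HG_l)$, and $\delta$ is monotone on closed subgroups. Since the only irreducible representation of $G_l$ is trivial, we have
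$$ d_\infty := \delta(\{ 1 \}) = \lim_{l \to \infty} \frac{d(k[G/G_l])}{[G : G_l]}. $$

\begin{lem} \label{lem:two.sided}
Put $s = [G : G_{l_0}]$. For every open $K \leq G$ and every non-zero $W \in \Rep(K)$,
$$ \delta(K) - s(\delta(K) - d_\infty) \leq \frac{d_K(W)}{\dim W} \leq \delta(K). $$
\end{lem}
\begin{proof}
Only the first inequality is new. Let $K' = K \cap G_{l_0}$, and choose $G_l \subseteq K'$ acting trivially on $W$. As $K'$ is pro-$p$, the module $W \otimes k[K'/G_l]$ is filtered by $[K' : G_l]$ copies of $W$. Therefore
$$ d_{K'}(W) \geq d_{G_l}(W) = \delta(G_l) \dim W \geq d_\infty \dim W. $$
Now $W$ embeds in $\Ind_{K'}^K W$. By Lemma~\ref{lem:defect}(b) and~\eqref{equ:defect.induced}, we obtain $\Delta_K(W) \leq s(\delta(K) - d_\infty) \dim W$.
\end{proof}

\subsection{Principal towers} \label{sec:harris}
The ring $\Lambda = \Z_p[[G]]$ is noetherian. For a finitely generated right $\Lambda$-module $M$, let $\rk M$ be its rank over the Ore domain $\Z_p[[G_l]]$, divided by $[G : G_l]$. This is independent of $l \geq l_0$ and additive in short exact sequences. Define $\rk_p$ in the same way for $\F_p[[G]]$-modules. We use the following form of the theorem of Harris; see~\cite{Harris, CE, BLLS}.

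\begin{thm} \label{thm:harris}
If $M$ is a finitely generated right $\Lambda$-module, then as $l \to \infty$,
$$ \frac{\dim (M \otimes_\Lambda \Q_p[G/G_l])}{[G : G_l]} \to \rk M, \qquad \frac{\dim (M \otimes_\Lambda \F_p[G/G_l])}{[G : G_l]} \to \rk_p (M/pM). $$
Moreover, the number $\beta_i$ of~\eqref{equ:beta} equals $\rk_p \varprojlim_l H_i(X_{G_l}, \F_p)$.
\end{thm}

If $M$ has no $p$-torsion, then $\rk_p(M/pM) = \rk M$. Indeed, $M$ has a finite free resolution over $\Z_p[[G_l]]$, and its reduction modulo $p$ resolves $M/pM$.

\section{Digit monomials and the affine group} \label{sec:digits}
\subsection{A filtration}
Let $V = \Z_p^e$. We list the base $p$ digits of $y \in V$ in a single sequence $y_0, y_1, \dots$ of elements of $\F_p$: for $0 \leq a < e$, the term $y_{ie+a}$ is the $i$-th digit of the $a$-th coordinate. For an integer $j \geq 0$ with base $p$ expansion $\sum j_s p^s$, put
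$$ m_j(y) = \prod_s y_s^{j_s}, $$
where $0^0 = 1$. By the Vandermonde determinant, the $m_j$ with $j < p^t$ form a basis of the functions of $y_0, \dots, y_{t-1}$. Hence the $m_j$ form a basis of $C(V)$. The next lemma extends the triangularity of~\cite[Lemma~3.1]{SW} to arbitrarily many digits. It is also a form of a familiar property of the Mahler basis.

\begin{lem} \label{lem:triangular}
For every $j$ there are functions $\phi_{j'} \in C(V)$ such that
$$ m_j(y + z) = m_j(z) + \sum_{j' < j} \phi_{j'}(y) \, m_{j'}(z) \qquad (y, z \in V). $$
\end{lem}
\begin{proof}
We have $(y + z)_s = z_s + c_s$, where $c_s$ is the sum of $y_s$ and a carry. Thus $c_s$ depends only on $y_0, \dots, y_s$ and $z_0, \dots, z_{s-1}$. Expand $\prod_s (z_s + c_s)^{j_s}$ and consider a term other than $m_j(z)$. Let $s$ be the largest index at which $z_s^{j_s}$ was not selected. The term is the product of $z_s^i \prod_{t > s} z_t^{j_t}$, for some $i < j_s$, with a locally constant function of $y$ and $z_0, \dots, z_{s-1}$. Its expansion in the basis $m_{j'}(z)$ therefore involves only $j' < j$.
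\end{proof}

\subsection{Matrix coefficients}
We now separate two variables by placing them in different ranges of digits. Separations of scales of this kind underlie Chai's rigidity theorem~\cite{Chai} and the faithfulness results of~\cite{Ardakov, HMS}.

\begin{lem} \label{lem:separation}
For every $t \geq 0$, the space $C(V^{t+1})$ is spanned by the functions
$$ (y, z^{(1)}, \dots, z^{(t)}) \mapsto f(y + x_1 z^{(1)} + \cdots + x_t z^{(t)}), $$
where $f \in C(V)$ and $x_1, \dots, x_t \in \Z_p$.
\end{lem}
\begin{proof}
The case $t = 0$ is trivial. Let $t = 1$, and let $S$ be the span in question. We show by induction on $j$ that $\phi(y) m_j(z) \in S$ for all $\phi \in C(V)$. Choose $u$ such that $\phi$ is constant on the cosets of $p^u V$. Write each $y \in V$ as $y' + p^u y''$, where $y'$ has coordinates in $\{ 0, \dots, p^u - 1 \}$, and put $f(y) = \phi(y) m_j(y'')$. By Lemma~\ref{lem:triangular},
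$$ f(y + p^u z) = \phi(y) \, m_j(y'' + z) = \phi(y) \, m_j(z) + \sum_{j' < j} \phi(y) \phi_{j'}(y'') \, m_{j'}(z). $$
The left-hand side lies in $S$ by definition, and the last sum lies in $S$ by induction. This proves the case $t = 1$.

For $t > 1$, the case just treated shows that $C(V^{t+1})$ is spanned by the products $f(y + x z^{(t)}) \, \psi(z^{(1)}, \dots, z^{(t-1)})$. To these we apply the statement for $t - 1$, with $y + x z^{(t)}$ in place of $y$.
\end{proof}

Let $Q \leq \GL(V)$ be a closed subgroup, and let $Q_c$ be its image in $\GL(V/p^c V)$. The finite group $A_c = (V/p^c V) \rtimes Q_c$ acts on $V/p^c V$ by $(v, h) x = v + hx$. Let $U_c = k[V/p^c V]$ be the corresponding permutation module. For $j \leq c$, we view the regular representation $k[Q_j]$ as an $A_c$-module through the projection $A_c \to Q_j$.

\begin{pro} \label{pro:subquotient}
For every $j \geq 1$ there exists $c \geq j$ such that $k[Q_j]$ is a subquotient of $U_c^{\oplus r}$, where $r = \dim U_c$.
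\end{pro}
\begin{proof}
Apply Lemma~\ref{lem:separation} with $t = e$, taking the $z^{(i)}$ to be the columns of a matrix $h$. It shows that every function on $V \rtimes Q$ that factors through $Q_j$ is a linear combination of functions $(v, h) \mapsto f(v + hx)$, with $f \in C(V)$ and $x \in V$. Finitely many $f$ suffice, and we choose $c \geq j$ so that they all factor through $V/p^c V$. Then every function on $A_c$ that factors through $Q_j$ is a linear combination of matrix coefficients of $U_c$.

Consequently, an element of $k[A_c]$ that annihilates $U_c$ maps to zero in $k[Q_j]$. So $k[Q_j]$ is a quotient of the image of $k[A_c]$ in $\mathrm{End}_k(U_c)$. As a left $A_c$-module, $\mathrm{End}_k(U_c)$ is isomorphic to $U_c^{\oplus r}$.
\end{proof}

\section{Approximation in non-normal towers} \label{sec:main}
\subsection{Preliminary computations}
Fix a closed subgroup $H \leq G$ with Lie algebra $\fh$. The adjoint action of $H$ preserves the free $\Z_p$-module $V = L/(L \cap \fh)$. Let $Q$ be the image of $H$ in $\GL(V)$, and use the notation of \S\ref{sec:digits} for this group. Put
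$$ H^{[j]} = \ker(H \to Q_j), \qquad H' = \bigcap_j H^{[j]} = \ker (H \to \GL(\fg/\fh)). $$
The following lemma says that the tower $G/HG_l$ looks the same at all small scales.

\begin{lem} \label{lem:affine.model}
Let $c \geq j \geq 1$. For all large $l$ there is a surjection $HG_l \to A_c$ through which $k[HG_l / HG_{l+c}]$ is the inflation of $U_c$. The composite $HG_l \to Q_j$ has kernel $H^{[j]} G_l$.
\end{lem}
\begin{proof}
We have $HG_l / HG_{l+c} = G_l / (H \cap G_l) G_{l+c}$. By~\ref{A2} and~\ref{A3}, for large $l$ the map $x \mapsto \exp(p^l x) HG_{l+c}$ identifies this set with $V/p^c V$. Under this identification, $\exp(p^l v) \in G_l$ acts by translation by $v$, and $h \in H$ acts by $\Ad(h)$. So $HG_l$ acts through the full group $A_c$ of affine maps, and the linear part of $\exp(p^l v) h$ is the image of $h$ in $Q_c$.
\end{proof}

\subsection{The isotropy representation}
Fix a subadditive function $d$ on $\Rep(G)$. The next statement is the main step of the paper. Its proof depends on the fact that the integer $r$ of Proposition~\ref{pro:subquotient} is independent of the scale $l$.

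\begin{pro} \label{pro:isotropy}
For every closed subgroup $H \leq G$, we have $\delta(H) = \delta(H')$.
\end{pro}
\begin{proof}
If $H$ is open, then $H' = H$, so assume that $V \neq 0$. Fix $j \geq 1$, and let $c$ and $r$ be as in Proposition~\ref{pro:subquotient}. Let $l \geq l_0$ be large enough for Lemma~\ref{lem:affine.model}, and put
$$ K = HG_l, \qquad K_1 = HG_{l+c}, \qquad K_2 = H^{[j]} G_l. $$
Thus $[K : K_1] = r$ and $[K : K_2] = |Q_j|$.

Choose an irreducible $\sigma \in \Rep(K_1)$ with $d_{K_1}(\sigma) = \delta(K_1) \dim \sigma$. It is trivial on the normal pro-$p$ subgroup $K_1 \cap G_{l_0}$. Since $K_1$ and $K$ have the same image in $G/G_{l_0}$, the representation $\sigma$ extends to $K$. By Lemma~\ref{lem:affine.model},
$$ \Ind_{K_1}^K \sigma \simeq \sigma \otimes U_c, \qquad \Ind_{K_2}^K \sigma \simeq \sigma \otimes k[Q_j]. $$
Applying~\eqref{equ:defect.induced} to these two modules, we find that
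\begin{align*}
\Delta_K(\sigma \otimes U_c) &= r \left( \delta(K) - \delta(K_1) \right) \dim \sigma, \\
\Delta_K(\sigma \otimes k[Q_j]) &\geq |Q_j| \left( \delta(K) - \delta(K_2) \right) \dim \sigma.
\end{align*}
By Proposition~\ref{pro:subquotient}, the module $\sigma \otimes k[Q_j]$ is a subquotient of $(\sigma \otimes U_c)^{\oplus r}$. Lemma~\ref{lem:defect} therefore yields
\begin{equation} \label{equ:key}
0 \leq \delta(HG_l) - \delta(H^{[j]} G_l) \leq r^2 \left( \delta(HG_l) - \delta(HG_{l+c}) \right).
\end{equation}
Let $l \to \infty$, keeping $j$, $c$, and $r$ fixed. The sequence $\delta(HG_l)$ converges, so the right-hand side of~\eqref{equ:key} tends to zero. Hence $\delta(H^{[j]}) = \delta(H)$ for all $j$.

By compactness, every open subgroup containing $H'$ contains some $H^{[j]}$. It follows that $\delta(H') = \inf_j \delta(H^{[j]}) = \delta(H)$.
\end{proof}

\begin{cor} \label{cor:core.free}
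If $H$ is strongly core-free, then $\delta(H) = d_\infty$.
\end{cor}
\begin{proof}
Define $H_0 = H$ and $H_{i+1} = (H_i)'$. Choose $i$ such that $H_i$ and $N = H_{i+1}$ have the same Lie algebra $\fn$. By Proposition~\ref{pro:isotropy} we have $\delta(H) = \delta(N)$, so it suffices to show that $N = 1$.

By construction, $N$ acts trivially on $\fg/\fn$. Differentiating, we see that $\fn$ is an ideal of $\fg$. By~\ref{A1} and~\ref{A3}, the subgroup $N \cap G_l = \exp(p^l L \cap \fn)$ is normalized by $G_l$ for large $l$. It is contained in $H$, so it is trivial, and $\fn = 0$. Now $N$ acts trivially on $\fg$. It therefore centralizes $G_l$, which forces $N = 1$.
\end{proof}

\subsection{The approximation theorem}
\begin{thm} \label{thm:main}
Let $d$ be a subadditive function on $\Rep(G)$. Let $(K_n)$ be a sequence of open subgroups of $G$ satisfying one of the following conditions.
\begin{enumerate}[label=(\alph*)]
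\item There is a strongly core-free subgroup $H$ such that every open subgroup containing $H$ contains $K_n$ for all large $n$.
\item The sequence $(K_n)$ is a Farber chain.
\item $\fg$ is simple, $G$ acts faithfully on $\fg$, and $[G : K_n] \to \infty$.
\end{enumerate}
Then for arbitrary non-zero $W_n \in \Rep(K_n)$ we have
$$ \lim_{n \to \infty} \frac{d(\Ind_{K_n}^G W_n)}{[G : K_n] \dim W_n} = d_\infty. $$
\end{thm}
\begin{proof}
By Lemma~\ref{lem:two.sided}, it suffices to prove that $\delta(K_n) \to d_\infty$. We always have $\delta(K_n) \geq d_\infty$. In case (a), we also have $\limsup \delta(K_n) \leq \delta(H)$, and Corollary~\ref{cor:core.free} applies. Case (b) is contained in case (a), with $H = \bigcap K_n$, by compactness and Lemma~\ref{lem:core.free}(a).

In case (c), it is enough to show that every subsequence has a further subsequence satisfying (a). By a diagonal argument, we may assume that for each $l \geq l_0$ the group $K_n G_l$ is independent of $n$ for large $n$. Call this group $K^{(l)}$. The $K^{(l)}$ decrease; let $H$ be their intersection. An open subgroup containing $H$ contains some $K^{(l)}$, and hence contains $K_n$ for large $n$.

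Suppose that $H$ is open, say $G_l \subseteq H$. For large $n$ we then have $G_l \subseteq K_n G_{l+1}$, so that $G_l = (K_n \cap G_l) G_{l+1}$. As $G_{l+1}$ is the Frattini subgroup of $G_l$, this gives $G_l \subseteq K_n$, contradicting $[G : K_n] \to \infty$. Thus $H$ is not open, and it is strongly core-free by Lemma~\ref{lem:core.free}(b).
\end{proof}

\subsection{Homology of covers}
\begin{cor} \label{cor:homology}
Theorems~\ref{thm:intro.farber} and~\ref{thm:intro.simple} hold.
\end{cor}
\begin{proof}
Take $d(W) = \dim H_i(X, W)$, where $W$ is viewed as a local system through $\varphi$. This is subadditive by the long exact sequence of homology. By Shapiro's lemma, $d(\Ind_K^G W) = \dim H_i(X_K, W)$. In particular $d_\infty = \beta_i$, and we conclude by Theorem~\ref{thm:main}.
\end{proof}

Now let $(\bG, \mathcal{D})$ be a Shimura datum of Hodge type whose Shimura varieties are compact, of complex dimension $D$. Fix a neat tame level $K^p$, small enough as in~\cite[\S4.1]{Scholze}. Scholze's theorem~\cite[Corollary~4.2.2]{Scholze} states that
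\begin{equation} \label{equ:scholze}
\varinjlim_{K_p} H^i(\mathrm{Sh}_{K^p K_p}(\C), \F_p) = 0 \qquad \text{for } i > D.
\end{equation}
Let $X = \Gamma \backslash \mathcal{D}^+$ be a connected component of some $\mathrm{Sh}_{K^p K_p}(\C)$, and let $G$ be the closure of $\Gamma$ in $\bG(\Q_p)$.

\begin{cor} \label{cor:shimura}
In this situation, $\beta_i = 0$ for $i \neq D$ and $\beta_D = |\chi(X)|$. Consequently, Theorem~\ref{thm:intro.shimura} holds.
\end{cor}
\begin{proof}
The tower $(X_{G_l})$ is cofinal with a compatible system of connected components of the varieties in~\eqref{equ:scholze}. Hence $\varinjlim_l H^i(X_{G_l}, \F_p)$ is a quotient of the group appearing there, and it vanishes for $i > D$. By duality and Theorem~\ref{thm:harris}, we have $\beta_i = 0$ for $i > D$. Poincar\'e duality on each $X_{G_l}$ gives $\beta_i = \beta_{2D-i}$, and multiplicativity of the Euler characteristic gives $\sum (-1)^i \beta_i = \chi(X)$. This determines all the $\beta_i$. Now apply Theorem~\ref{thm:intro.farber}.
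\end{proof}

\subsection{An example: principal series of $\GL_2$}
We return to the representations studied in~\cite{SW}. Let $\mcO$ be the ring of integers of a finite extension $F/\Q_p$, and let $q = |\mcO/\fm|$. Let $B$ be the upper triangular Borel subgroup, and let $I_n(\chi)$ be the representation of $\GL_2(\mcO/\fm^n)$ induced from a character $\chi$ of $B(\mcO/\fm)$. Write $K(n)$ for the principal congruence subgroup of level $\fm^n$, and $Z_1$ for the group of scalar matrices in $K(1)$.

\begin{cor}
Let $\pi$ be an admissible smooth $k$-representation of $\GL_2(\mcO)/Z_1$ such that $\dim \pi^{K(n)} = o(q^{3n})$. Then $\dim \Hom_{\GL_2(\mcO)}(I_n(\chi), \pi) = o(q^n)$.
\end{cor}
\begin{proof}
Let $G = K(1)/Z_1$, which is open in $\mathrm{PGL}_2(F)$, and let $d(W) = \dim \Hom_G(W, \pi)$. The image $G(n)$ of $K(n)$ has index $q^{3(n-1)}$ in $G$, so $d_\infty = 0$. The restriction of $I_n(\chi)$ to $G$ is the direct sum of $q + 1$ permutation modules $k[G/HG(n)]$, each of dimension $q^{n-1}$. Here $H$ runs over the stabilizers of $q + 1$ fixed points of $\mathbb{P}^1(F)$, one in each residue class. These are strongly core-free by Lemma~\ref{lem:core.free}(c), so Theorem~\ref{thm:main}(a) gives $d(I_n(\chi)) = o(q^n)$.
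\end{proof}

\section{The weight aspect and the conjecture of Guerrero S\'anchez and Souza} \label{sec:weights}
In this section $\bG$ is a split adjoint semisimple group over $\Z$, and we take $G = \bG(\Z_p)$ and $k = \F_p$. For a dominant weight $\lambda$, let $V_\lambda$ be the irreducible representation over $\Q_p$ with highest weight vector $v_\lambda$. Fix a sequence $(\lambda_n)$ of dominant weights that tends to infinity on each simple factor of $\bG$.

\subsection{A family of lattices}
Let $R_\lambda$ be the space of functions $G \to \Q_p$ of the form $g \mapsto \xi(g v_\lambda)$, with $\xi \in V_\lambda^*$. Under left translation, $R_\lambda \simeq V_\lambda^*$. Since $v_\lambda \otimes v_\mu$ generates a copy of $V_{\lambda + \mu}$, we have $R_\lambda R_\mu \subseteq R_{\lambda + \mu}$. The $\Z_p$-valued functions form a $G$-stable lattice $R_\lambda^0 \subset R_\lambda$. Its reduction $\overline{R}_\lambda = R_\lambda^0 / p R_\lambda^0$ embeds in $C(G)$, and $\overline{R}_\lambda \overline{R}_\mu \subseteq \overline{R}_{\lambda + \mu}$. For $\mathrm{SL}_2$, lattices of this kind were used in~\cite{Marshall}.

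\begin{lem} \label{lem:density}
Let $\nu$ be a dominant weight, and let $H \leq G$ be the stabilizer of the line $\Q_p v_\nu$. For every open subgroup $K \supseteq H$ there exists $m \geq 1$ such that $C(G/K) \subseteq \overline{R}_{m\nu}$.
\end{lem}
\begin{proof}
Choose a $G$-stable lattice in $V_\nu$ in which $v_\nu$ is primitive, and choose a basis of it. The coordinates $x_0, \dots, x_N$ of $g v_\nu$ belong to $R_\nu^0$, and at each $g \in G$ at least one of them is a unit. They embed $G/H$ in $\mathbb{P}^N(\Q_p)$ as a closed subset. Thus every element of $C(G/K)$ is the restriction of a locally constant function on $\mathbb{P}^N(\Q_p)$. That function is a sum of functions $\phi$, each supported in one of the charts where some $x_i$ is a unit.

Suppose that $\phi$ is supported where $x_0$ is a unit. This chart is $\Z_p^N$. By Mahler's theorem there is a polynomial $P$ over $\Q_p$ that is $\Z_p$-valued on $\Z_p^N$ and reduces to $\phi$. If $m \geq \deg P$, then $x_0^m P(x_1/x_0, \dots, x_N/x_0)$ is a form of degree $m$, so it defines an element of $R_{m\nu}$. If $p - 1$ divides $m$, it reduces to $\phi$ wherever $x_0$ is a unit. If $m$ is large enough, it is divisible by $p$ wherever $x_0$ is not a unit. As $C(G/K)$ is finite, a single $m$ serves for all its elements.
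\end{proof}

\begin{pro} \label{pro:lattices}
For every subadditive function $d$ on $\Rep(G)$,
$$ \limsup_{n \to \infty} \frac{d(\overline{R}_{\lambda_n})}{\dim V_{\lambda_n}} \leq d_\infty. $$
\end{pro}
\begin{proof}
We may pass to a subsequence along which the upper limit is attained and, for each simple root $\alpha$, the integer $\langle \lambda_n, \alpha^\vee \rangle$ is either constant or tends to infinity. Let $J$ be the set of simple roots for which it tends to infinity. By hypothesis, $J$ meets every simple factor. Choose a dominant weight $\nu$ with $\langle \nu, \alpha^\vee \rangle > 0$ exactly for $\alpha \in J$. The stabilizer $H$ of $\Q_p v_\nu$ is then strongly core-free by Lemma~\ref{lem:core.free}(c).

Let $K \supseteq H$ be open, and put $\mu = m\nu$, with $m$ as in Lemma~\ref{lem:density}. For large $n$ the weight $\lambda_n - \mu$ is dominant. Let $Y_n$ be the span of the products $C(G/K) \cdot \overline{R}_{\lambda_n - \mu}$, so that
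$$ \overline{R}_{\lambda_n - \mu} \subseteq Y_n \subseteq \overline{R}_{\lambda_n}. $$
The space $Y_n$ is stable under $G$ and under multiplication by the indicator functions $1_{gK}$. Hence $Y_n = \bigoplus_{gK} 1_{gK} Y_n \simeq \Ind_K^G (1_K Y_n)$, and Lemma~\ref{lem:defect}(a) gives
$$ d(\overline{R}_{\lambda_n}) \leq \delta(K) \dim Y_n + \delta(G) \left( \dim V_{\lambda_n} - \dim V_{\lambda_n - \mu} \right). $$
If $\beta$ is a positive root with $\langle \mu, \beta^\vee \rangle \neq 0$, then $\langle \lambda_n, \beta^\vee \rangle \to \infty$. So Weyl's dimension formula shows that $\dim V_{\lambda_n - \mu} / \dim V_{\lambda_n} \to 1$. The upper limit in the statement is therefore at most $\delta(K)$. Taking the infimum over $K$, we conclude by Corollary~\ref{cor:core.free}.
\end{proof}

\subsection{Approximation in characteristic zero}
\begin{pro} \label{pro:rank}
If $M$ is a finitely generated right module over $\Lambda = \Z_p[[G]]$, then
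$$ \lim_{n \to \infty} \frac{\dim (M \otimes_\Lambda V_{\lambda_n})}{\dim V_{\lambda_n}} = \rk M. $$
\end{pro}
\begin{proof}
The hypothesis on $(\lambda_n)$ is preserved by duality, so we may replace $V_{\lambda_n}$ by $R_{\lambda_n}$. Let $M_0$ be the quotient of $M$ by its $p$-power torsion, and put $d(W) = \dim (M_0 \otimes_\Lambda W)$ for $W \in \Rep(G)$. This function is subadditive, and $d_\infty = \rk M$ by \S\ref{sec:harris}.

The $\Z_p$-module $M_0 \otimes_\Lambda R_{\lambda_n}^0$ is finitely generated. Its rank is $\dim (M \otimes_\Lambda R_{\lambda_n})$, and its reduction modulo $p$ has dimension $d(\overline{R}_{\lambda_n})$. By Proposition~\ref{pro:lattices}, the upper limit of the ratio in the statement is at most $\rk M$.

For the lower limit, choose an exact sequence $0 \to M' \to \Lambda^t \to M \to 0$. Then
$$ \dim (M \otimes_\Lambda R_{\lambda_n}) \geq t \dim R_{\lambda_n} - \dim (M' \otimes_\Lambda R_{\lambda_n}). $$
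The module $M'$ is finitely generated, with $\rk M' = t - \rk M$. Applying the upper bound to $M'$ completes the proof.
\end{proof}

\begin{thm} \label{thm:weights}
Let $X$ be a connected CW complex of finite type such that $\Gamma = \pi_1(X)$ is a subgroup of $\bG(\C)$. Then for every $i \geq 0$, the ratio $\dim H_i(X, V_{\lambda_n})/\dim V_{\lambda_n}$, formed with complex coefficients, converges to $b_i^{(2)}(\widetilde{X})$.
\end{thm}
\begin{proof}
As $\Gamma$ is finitely generated, it lies in $\bG(A)$ for a finitely generated subring $A \subset \C$. By Cassels' embedding theorem~\cite{Cassels}, the ring $A$ embeds in $\Z_p$ for some prime $p$. Thus $\Gamma$ embeds in $G = \bG(\Z_p)$. The representations $V_{\lambda_n}$ are defined over $\Q$, so the dimensions in question can be computed over the fraction field of $A$, and hence over $\Q_p$.

Let $C_\bullet = C_\bullet(\widetilde{X}) \otimes_{\Z[\Gamma]} \Lambda$. This is a complex of free right $\Lambda$-modules, of finite ranks $c_i$. Let $M_i$ be the cokernel of $C_{i+1} \to C_i$. For every continuous finite-dimensional $\Q_p$-representation $W$ of $G$,
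$$ \dim H_i(X, W) = \dim (M_i \otimes_\Lambda W) + \dim (M_{i-1} \otimes_\Lambda W) - c_{i-1} \dim W. $$
Apply this formula to $W = V_{\lambda_n}$ and to $W = \Q_p[G/G_l]$. By Proposition~\ref{pro:rank} and Theorem~\ref{thm:harris}, respectively, the ratio $\dim H_i(X, W)/\dim W$ converges in both cases to $\rk M_i + \rk M_{i-1} - c_{i-1}$.

The groups $\Gamma_l = \Gamma \cap G_l$ form a chain of normal subgroups of finite index with trivial intersection, and the restriction of $\Q_p[G/G_l]$ to $\Gamma$ is a direct sum of copies of $\Q_p[\Gamma/\Gamma_l]$. By L\"uck's theorem~\cite{Luck94}, the second of the two limits is $b_i^{(2)}(\widetilde{X})$. Hence so is the first.
\end{proof}

\end{document}
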